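\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\merto}{\dashrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Bl}{Bl}
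\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The obstruction to meromorphic approximation]{The topological obstruction to\\ meromorphic approximation of maps into\\ rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact set in a Stein manifold $X$, convex with respect to hypersurfaces, and let $Y$ be a rationally connected smooth projective variety. We find the obstruction to approximating a holomorphic map from a neighborhood of $K$ to $Y$ by meromorphic maps on $X$. If $X$ has finite homotopy type, approximation is possible exactly when the map extends continuously to a blow-up of $X$ with center disjoint from $K$. If the homology of $Y$ is torsion free, then for every $X$ it is possible exactly when the complex cobordism classes pulled back from $Y$ extend to $X$. For $\dim X\le3$, ordinary cohomology decides the question for all $X$ and $Y$. The proofs use combs of rational curves and a procedure which removes blow-ups at the cost of changing the target.
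\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and notation}
A compact set $K$ in a Stein manifold $X$ is \emph{convex with respect to hypersurfaces} if every point outside $K$ is a zero of a holomorphic section of a line bundle which has no zeros on $K$. On such a set, holomorphic functions are limits of meromorphic functions on $X$ \cite{Hi71}. For maps to a projective variety $Y$ there are topological obstructions. Zeron \cite{Ze06} proved approximation for maps from a rationally convex set $K\subset\C^n$ to $\PP^m$ when $\check H^2(K;\Z)=0$. Kusakabe and Miyazaki \cite[Theorem 1.1]{KM26} proved it when $Y$ is algebraically elliptic and the map extends continuously to $X$. For such $Y$ they also showed that approximability is equivalent to being homotopic to a meromorphic map \cite[Theorem 1.2]{KM26}; see \cite{BK23} for an algebraic precursor. For rationally connected $Y$, Du, Guo and Xie \cite{DGX26} settled the case $\dim X=1$, and An, Du, Guo, Wang and Xie \cite{ADGWX26} proved that $Y$ is Oka, which covers continuously extendable maps on holomorphically convex sets.

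These results do not say which homotopy classes of maps $K\to Y$ contain a meromorphic map. Continuous extendability is not necessary. For example, the rational map $[z_1+iz_2:z_3+iz_4]$ restricts to the Hopf map on the polynomially convex sphere $S^3\subset\R^4\subset\C^4$. We replace it by a condition which is both necessary and sufficient.

A \emph{rationally connected variety} will always be smooth and projective. This class contains all Fano manifolds and all algebraically elliptic smooth projective varieties. We write $\cO(K,Y)$ for the maps to $Y$ which are holomorphic near $K$, and $\dom\psi$ for the largest open set on which a rational map $\psi$ is regular. Cohomology of $K$ means the direct limit over its neighborhoods, and $MU^*$ is complex cobordism.

\subsection{Main theorems}
In the three theorems below, $X$ is a connected Stein manifold, $K\subset X$ is a nonempty compact set which is convex with respect to hypersurfaces, $Y$ is a rationally connected variety, and $f\in\cO(K,Y)$. Consider the following conditions.
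\begin{enumerate}
\item[(A)] $f$ is a uniform limit on $K$ of meromorphic maps $X\merto Y$ which are holomorphic near $K$.
\item[(T)] There is a coherent ideal sheaf $\cI\subset\cO_X$, with zero set disjoint from $K$, such that $f|_K$ extends to a \emph{continuous} map from the blow-up $\Bl_\cI X$ to $Y$.
\end{enumerate}

\begin{theorem}\label{thm:main1}
Condition \textup{(A)} implies \textup{(T)}. Conversely, assume \textup{(T)}.
\begin{enumerate}[(1)]
\item If $X$ has the homotopy type of a finite CW complex, then \textup{(A)} holds.
\item For arbitrary $X$, condition \textup{(A)} holds with $X$ replaced by any relatively compact domain containing $K$. It holds on $X$ itself if $\cI=\cO_X$.
\end{enumerate}
\end{theorem}

Part (1) applies to $\C^n$, to affine algebraic manifolds and to smoothly bounded strongly pseudoconvex Stein domains. The continuous extension in (T) is subject to no positivity or Hodge-theoretic condition on the exceptional fibers. The hypothesis of \cite[Theorem 1.1]{KM26} is the case $\cI=\cO_X$.

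In the next two theorems the criterion is computable, and the topology of $X$ is unrestricted.

\begin{theorem}\label{thm:main2}
If $H_*(Y;\Z)$ is torsion free, then \textup{(A)} and \textup{(T)} are both equivalent to
\[
f^*MU^*(Y)\subset\operatorname{im}\bigl(MU^*(X)\to MU^*(K)\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:main3}
If $\dim X\le3$, then \textup{(A)} and \textup{(T)} are both equivalent to
\[
f^*H^i(Y;\Gamma)\subset\operatorname{im}\bigl(H^i(X;\Gamma)\to H^i(K;\Gamma)\bigr)\quad\text{for }i=2,3\text{ and }\Gamma=H_i(Y;\Z).
\]
\end{theorem}

\begin{corollary}\label{cor:torus}
Let $Y$ be a rationally connected variety with torsion-free homology. A continuous map from the torus $\{|z_1|=\dots=|z_n|=1\}$ to $Y$ is a uniform limit of meromorphic maps $\C^n\merto Y$, holomorphic near the torus, if and only if it induces zero on reduced integral cohomology.
\end{corollary}

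Of these maps, \cite[Theorem 1.1]{KM26} reaches only the null-homotopic ones.

\begin{remark}
We do not know whether (T) implies (A) globally in the one remaining case, in which $\dim X\ge4$, $X$ is not of finite homotopy type, $H_*(Y;\Z)$ has torsion and $\cI\ne\cO_X$. We do not treat parameters, interpolation, singular sources or the location of the indeterminacy, all of which are handled in \cite{KM26} under the stronger hypotheses made there. Rational connectedness cannot be replaced by the Oka property \cite[Remark 6.2]{KM26}.
\end{remark}

\subsection{Combs and virtual extensions}
Since $Y$ is not known to be unirational, algebraic sprays are not available. We use combs instead (Section \ref{sec:combs}) and deduce that approximability depends only on the homotopy class (Section \ref{sec:runge}). The main step is Proposition \ref{prop:descent}. It trades a continuous map from a blow-up to $Y$ for a continuous map from the original space to another rationally connected variety $V$, followed by a rational map $V\merto Y$. The Oka principle is then applied to $V$.

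Attaching all conjugates of a rational curve to a constant handle is an idea of Koll\'ar \cite{Ko99}, and rational curves are grafted to prove Runge theorems in \cite{Go12,DGX26}. Gluing sprays through a nonlinear Cousin problem is the standard method of Oka theory \cite{F17}. Lemma \ref{lem:factor} combines Lempert's use of Popescu's theorem \cite{Le95} with a substitution familiar from Artin approximation \cite{Ar69}. The necessity of the cobordism condition is in the spirit of \cite{To97}, and its sufficiency relies on \cite{Wi73,RW77}.

\section{Preliminaries}

\subsection{Known results}
If $\sigma$ is a holomorphic section of a line bundle $L$ on a Stein manifold $X$, we call $K$ \emph{$\sigma$-convex} if it is a holomorphically convex compact subset of the Stein manifold $X\setminus\{\sigma=0\}$. We use the following facts.
\begin{enumerate}[(F1),leftmargin=*]
\item A rationally connected variety is Oka, and so is the complement in it of an algebraic subset of codimension at least two \cite[Theorem 1.10 and \S5]{ADGWX26}. Every continuous map from a Stein manifold to an Oka manifold is homotopic to a holomorphic one, with approximation on a holomorphically convex compact set near which it is already holomorphic. Homotopic holomorphic maps are homotopic through holomorphic maps \cite[Theorem 5.4.4]{F17}.
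\item If $K$ is convex with respect to hypersurfaces, every neighborhood of $K$ contains a $\sigma$-convex set containing $K$, for some $\sigma$ \cite[Lemma 2.4]{KM26}. If $K$ is $\sigma$-convex, $\mathcal J$ is a coherent ideal sheaf and $E$ is a vector bundle, then every section of $\mathcal J\cO(E)$ near $K$ is a uniform limit on $K$ of quotients $u/\sigma^m$, where $u$ is a global section of $\mathcal J\cO(E\otimes L^m)$ \cite[Proposition 4.1]{KM26}.
\item A continuous map from a compact set $T\subset\R^m$ to a complex manifold is a uniform limit of maps holomorphic near $T$ in $\C^m$. Indeed, it can be approximated by real analytic maps, using Grauert's embedding theorem and a tubular neighborhood. Likewise, continuous sections over $T$ of a holomorphic vector bundle on a Stein neighborhood are limits of global holomorphic sections.
\item For a nonzero coherent ideal sheaf $\cI$ on a connected complex manifold $X$, there is a proper map $X''\to X$ from a manifold which factors through $\Bl_\cI X$ and is biholomorphic off the zero set of $\cI$. Near any compact subset of $X$ it is a finite composition of blow-ups with smooth centers lying over that zero set \cite{Wl09}.
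\end{enumerate}
Maps to a manifold which are defined near $K$ and homotopic on $K$ are homotopic near $K$. A meromorphic map from a manifold to $Y\subset\PP^l$ has the form $[\widetilde F]$, where $\widetilde F$ is a tuple of sections of a line bundle whose common zero set is the indeterminacy set.

\subsection{Affine models}
For $Y\subset\PP^l$ rationally connected, the pairs consisting of a point of $Y$ and a hyperplane not containing it form an affine variety $J(Y)$, which is an affine-space bundle over $Y$. Let $U\subset\C^N$ be the total space of the normal bundle of $J(Y)$ in an affine space. We call $U$ an \emph{affine model} of $Y$. It has trivial tangent bundle, it is Oka \cite[Theorem 5.5.4]{F17}, and a smooth projective compactification $\overline U$ is rationally connected. The projection $U\to Y$ is a homotopy equivalence. Continuous maps to $Y$, and holomorphic maps from Stein manifolds to $Y$, lift to $U$.

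A meromorphic map $[\widetilde F]\colon X\merto Y$ which is holomorphic near a $\sigma$-convex set $K$ lifts to a meromorphic map to $U$, that is, an $N$-tuple of meromorphic functions, which is holomorphic near $K$. To see this, solve $\sum\ell_i\widetilde F_i=1$ near $K$ and approximate the $\ell_i$ by (F2). This gives a lift to $J(Y)\subset U$.

Put $n=\dim U$ and fix an algebraic frame $\vartheta_1,\dots,\vartheta_n$ of $TU$. For small $w\in\C^n$, let $e(y,w)$ be the time-one flow of $\sum w_i\vartheta_i$ starting at $y$. Then $e(y,\cdot)$ is a chart centered at $y$.

\subsection{Factoring meromorphic maps}
\begin{lemma}\label{lem:factor}
Let $F$ be a meromorphic map from a connected Stein manifold $\Omega$ to a rationally connected variety $Y$, and let $Q\subset\Omega$ be compact. Then there are a rationally connected variety $V$, a rational map $\psi\colon V\merto Y$ and $h\in\cO(Q,V)$ such that $F=\psi\circ h$, and $h(x)\in\dom\psi$ whenever $F$ is holomorphic at $x\in Q$.
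\end{lemma}

\begin{proof}
Write $F=[\widetilde F]$ and choose sections $\ell_0,\dots,\ell_k$ of the dual line bundle without common zeros. The products $\widetilde F_i\ell_j$ define a holomorphic map to the affine cone $\cZ\subset\C^l$ over $Y\times\PP^k$, which takes the value $0$ only on the indeterminacy set. Enlarge $Q$ to a connected, semianalytic, holomorphically convex compact set. Then $\cO(Q)$ is a regular Noetherian ring \cite{Fr67}, hence a filtered colimit of smooth $\C$-algebras by Popescu's theorem \cite[Tag 07GC]{St}. So near $Q$ our map factors through a morphism $\xi\colon S\to\cZ$, with $S$ smooth, affine and irreducible, and $\xi\not\equiv0$.

Replacing $S$ by the total space of a vector bundle, we may embed it in $\C^m$ with trivial normal bundle. On a Zariski neighborhood $S^+$ of $S$, its ideal is then generated by a tuple $g$ with independent differentials along $S$. Extend $\xi$ to a polynomial map on $\C^m$. Choose a tuple $\phi$ of $\operatorname{codim}\cZ$ equations of $\cZ$ and a splitting $z=(z',z'')$ of the coordinates such that the square matrix $J=\partial_{z'}\phi(\xi)$ has determinant $\delta\not\equiv0$ on $S$. On $S^+$ write $\phi\circ\xi=Ag$ with a regular matrix $A$. The substitution
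\[
z=\xi(s)+\bigl(\delta\operatorname{adj}(J)v',\,\delta^2v''\bigr)
\]
gives $\phi(z)=Ag+\delta^2\bigl(v'+\partial_{z''}\phi(\xi)v''+R(s,v)\bigr)$, where $R$ is a polynomial of order at least two in $v$. Let $V_1$ be the set of $(s,w,v)$ with $s\in S^+$ and
\[
g(s)=\delta(s)^2w,\qquad A(s)w+v'+\partial_{z''}\phi(\xi)v''+R(s,v)=0.
\]
By the Jacobian criterion, $V_1$ is smooth along $S\times\{0\}\times\{0\}$. Over $\{\delta\ne0\}$ the map $(s,w,v)\mapsto(s,z)$ is an isomorphism from $V_1$ onto $S^+\times\{\phi=0\}$. Hence the component of $V_1$ containing $S$ is birational to $\C^m\times\cZ$, and $z$ is a morphism from it to $\cZ$ extending $\xi$. Let $V$ be a smooth projective compactification of its smooth locus, and let $\psi$ be $z$ followed by $\cZ\setminus\{0\}\to Y$. Since $V$ is birational to the product of $Y$ and an affine space, it is rationally connected.
\end{proof}

\section{Combs}\label{sec:combs}

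\subsection{Teeth}
Let $U$ be an affine model, let $B$ be $U$ or $U\times\C$, and let $y\colon B\to U$ be the projection. For a point $z$ of an affine space put $\la z\ra=2+|z|$. For quantities depending on $\beta\in B$, we write $x\lesssim x'$ if $x\le\la\beta\ra^kx'$ for a constant $k$.

\begin{definition}
A \emph{tooth} over $B$ consists of an irreducible affine variety $S$, an \'etale morphism $p\colon S\to B$ and a rational map $C=C_1/C_0\colon S\times\C\merto U$. Here $C_0(\tau,s)$ and the components of $C_1(\tau,s)$ are regular on $S\times\C$, and we require $C_0(\tau,0)=1$ and $C(\tau,0)=y(p(\tau))$.
\end{definition}

Embed $S$ in an affine space, with the components of $p$ among the coordinates. The fields $\vartheta_i$ lift through $B$ to $S$. Let $E(\tau,w)$ be the corresponding time-one flow. There is $k_0$ such that, with $\rho(\tau)=\la\tau\ra^{-k_0}$ and $y=y(p(\tau))$, we have for $|w|,|s|\le\rho(\tau)$
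\begin{equation}\label{eq:tooth}
\begin{gathered}
|C_0(E(\tau,w),s)-1|\le\tfrac12,\qquad C(E(\tau,w),s)=e\bigl(y,w+c(\tau,w,s)\bigr),\\
|c|+|\partial_wc|\le|s|/\rho(\tau),
\end{gathered}
\end{equation}
with $c$ holomorphic. Indeed, $C_0$, $C_1$, the vector fields and the coframe dual to $(\vartheta_i)$ are polynomial. So the flows exist, and the charts $e(y,\cdot)$ can be inverted, on balls whose radii are negative powers of $\la\tau\ra$ and $\la y\ra$. Since $c(\tau,w,0)=0$, the last bound follows from Cauchy's estimates after increasing $k_0$.

Let $p\colon\overline S\to B$ be the normalization of $B$ in the function field of $S$. It is finite, of some degree $d$, and $S$ is open in $\overline S$ by Zariski's main theorem. Let $\mathfrak a$ be a power of the ideal of $\overline S\setminus S$ which multiplies all monomials of degree at most $k_0$ in the coordinates of $S$ into regular functions on $\overline S$. Regular functions on $\overline S$ are integral over $B$, so they are $\lesssim1$. Thus
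\begin{equation}\label{eq:b}
|b(\tau)|\lesssim\rho(\tau)\qquad(b\in\mathfrak a,\ \tau\in S,\ \beta=p(\tau)).
\end{equation}
Fix a nonzero $b\in\mathfrak a$ which generates the function field of $S$ over that of $B$. We may prescribe $b$ modulo any nonzero ideal contained in $\mathfrak a$, because the extension has only finitely many intermediate fields. If $\tau_1,\dots,\tau_d$ are the points over $\beta$, counted with multiplicity, and $b_j=b(\tau_j)$, put
\[
\nu(\tau_j)=b_j\prod_{i\ne j}(b_j-b_i),\qquad r(\tau_j)=\tfrac18\min\bigl\{1,|b_j|,|b_j-b_i|\ (i\ne j)\bigr\}.
\]
The function $\nu$ is regular on $\overline S$, and $\{\nu\ne0\}\subset S$.

\subsection{Smoothing}
We attach the curves $C(\tau_j,\cdot)$ at the points $b_j$ to the constant curve $y(\beta)$, and smooth the resulting comb.

\begin{proposition}\label{prop:comb}
There are an integer $k\ge1$ and polynomials $G_0,G_1$ in $t$, with $G_0$ monic and $\deg G_1\le\deg G_0$, whose coefficients are holomorphic and $\lesssim1$ on $\{(\beta,\lambda)\in B\times\C:|\lambda|<\la\beta\ra^{-k}\}$, such that $G=G_1/G_0$ takes values in $U$ and has the following properties.
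\begin{enumerate}[(a)]
\item $G(\beta,0,t)=y(\beta)$.
\item If $p(\tau)=\beta$, $\nu(\tau)\ne0$ and $0<|t-b(\tau)|<r(\tau)$, then
\[
G(\beta,\lambda,t)=C\Bigl(E(\tau,w),\frac{\lambda\nu(\tau)^3}{t-b(\tau)}\Bigr),
\]
and $G_0\ne0$ wherever the denominator $C_0$ on the right is nonzero. Here $w=w(\tau,\lambda,t)$ is holomorphic for $|t-b(\tau)|<r(\tau)$, and $|w|\lesssim|\lambda|$.
\item If $\tau$ is the only point over $\beta$ with $\nu(\tau)\ne0$, then the coefficient of $1/t$ in the expansion of $\partial_\lambda G(\beta,0,t)$ at infinity is $\nu(\tau)^3\partial_sC(\tau,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B^\circ$ be the dense Zariski open set over which $\nu$ has no zeros. Take $\beta\in B^\circ$ and write $r_j,\rho_j,\nu_j$ for the values at $\tau_j$. By \eqref{eq:b}, $|\nu_j|\lesssim\min(r_j,\rho_j)$. Therefore
\[
\mu:=\sum_j\frac{|\lambda\nu_j^3|}{r_j^2\rho_j}\lesssim|\lambda|.
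\]

\emph{Step 1: the gluing problem.} The discs $D_j=\{|t-b_j|<2r_j\}$ are disjoint and do not contain $0$. For holomorphic maps $w_j\colon D_j\to\C^n$ bounded by $\rho_j$, consider
\[
c_j(t)=c\bigl(\tau_j,w_j(t),\lambda\nu_j^3/(t-b_j)\bigr)
\]
on the annulus $A_j=\{r_j/2<|t-b_j|<2r_j\}$. If $\mu\le1$, then $c_j$ is defined, and its supremum norm satisfies $\|c_j\|\le2|\lambda\nu_j^3|/(r_j\rho_j)$. Write $c_j=c_j^++c_j^-$, where $c_j^-$ is the part of the Laurent series with negative exponents. Put
\[
w_0(t)=\sum_i\bigl(c_i^-(t)-c_i^-(0)\bigr),\qquad (\Phi w)_j=w_0-c_j.
\]
Then $(\Phi w)_j$ extends holomorphically to $D_j$. For $t\in D_j$ and $i\ne j$, Cauchy's formula on $|\zeta-b_i|=r_i$ gives
\[
|c_i^-(t)-c_i^-(0)|\le|t|\,\|c_i\|/r_i\le2|b_j|\,\|c_i\|/r_i.
\]
The terms $c_j^+$ and $c_j^-(0)$ are bounded by a universal multiple of $\|c_j\|$, and $r_j\le|b_j|$. Hence, for a universal constant $c_*$,
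\[
\|(\Phi w)_j\|\le c_*|b_j|\sum_i\|c_i\|/r_i\le2c_*\mu|b_j|.
\]
The same estimate for differences, together with \eqref{eq:tooth}, shows that $\Phi$ has Lipschitz constant at most $2c_*\mu\max|b_i|$ for the norm $\max_j\|w_j\|/|b_j|$. By \eqref{eq:b}, if $k$ is large and $|\lambda|<\la\beta\ra^{-k}$, then $\Phi$ is a contraction of the set $\{\|w_j\|\le\rho_j\text{ for all }j\}$. Its fixed point is holomorphic in $(\beta,\lambda,t)$, as a uniform limit of iterates. It satisfies $|w_j|\lesssim|\lambda|$, and $|w_0|\lesssim|\lambda|$ outside the discs $|t-b_j|\le r_j/2$.

\emph{Step 2: the rational curve.} Define $G=e(y(\beta),w_0(t))$ outside these smaller discs, and define $G$ on $D_j$ by the formula in (b) with $w=w_j$. The definitions agree on $A_j$ because $w_0=w_j+c_j$. Let $d_0$ bound the degrees of $C_0$ and $C_1$ in $s$. After multiplication by $(t-b_j)^{d_0}$, the numerator and denominator in (b) are holomorphic on $D_j$. By \eqref{eq:tooth} and Rouch\'e's theorem, this denominator has exactly $d_0$ zeros in $D_j$.

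Let $G_0$ be the monic polynomial with these $dd_0$ zeros. Then $G_1=G_0G$ is a polynomial of degree at most $dd_0$. The coefficients of both are holomorphic in $(\beta,\lambda)$. They are $\lesssim1$ by Cauchy's estimates on $|t|=1+\max|b_j|$. Riemann's theorem extends them, and the function $w$ in (b), across $B\setminus B^\circ$. Properties (a) and (b) persist by continuity and Hurwitz's theorem.

Finally, on $B^\circ$ we have $c_j=\lambda\nu_j^3\partial_sc(\tau_j,0,0)/(t-b_j)+O(\lambda^2)$. So the coefficient in (c) equals $\sum_j\nu_j^3\partial_sC(\tau_j,0)$. Each summand is $\lesssim|\nu_j|^2$, so (c) follows by continuity.
\end{proof}

\subsection{Teeth defined over all of $U$}
\begin{lemma}\label{lem:teeth}
For every $y_0\in U$ there are finitely many teeth over $U\times\C$ with the following properties. For each of them, $p$ is an isomorphism over $U\times\{0\}$, and there is an algebraic vector field $\xi$ on $U$ such that
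\[
\partial_sC(\tau,0)=a\,\xi(y)+O(a^2)\qquad\text{near }p^{-1}(U\times\{0\}),\quad(y,a)=p(\tau).
\]
The vectors $\xi(y_0)$ span $T_{y_0}U$.
\end{lemma}

\begin{proof}
There is a very free curve $\PP^1\to\overline U$ sending $0$ to $y_0$ \cite[IV.3.9]{Ko96}. At this curve the space of morphisms is smooth, and taking the $1$-jet at $0$ is a submersion. So the velocities at $0$ of very free curves through $y_0$ span $T_{y_0}U$. Fix such a curve, with velocity $v$. An affine slice through it in the space of morphisms, \'etale over $U$ under evaluation at $0$, gives a tooth over $U$ and a point $\tau_0$ over $y_0$ with $\partial_sC(\tau_0,0)=v$.

Choose $b$ equal to $1$ at $\tau_0$ and to $0$ at the other points over $y_0$, and apply Proposition \ref{prop:comb}. Substituting $t=1/s$ gives $G=C_1'/C_0'$, with polynomials $C_0',C_1'$ in $s$ and $C_0'|_{s=0}=1$. The Taylor coefficients in $\lambda$ of their coefficients are holomorphic on $U$ with polynomial growth, hence regular. By (a) and (c), $G=y$ for $\lambda=0$, and $\partial_sG|_{s=0}=\lambda\xi(y)+O(\lambda^2)$ with $\xi(y_0)=v$.

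The condition that $C_1'/C_0'$ take values in $U$ is a polynomial system in the coefficients, which we have solved in formal power series in $\lambda$ over $U$. By Artin approximation for the henselization of $U\times\C$ along $\{\lambda=0\}$ \cite[Tag 0AH5]{St}, there is a solution congruent to ours modulo $\lambda^2$ on an affine \'etale neighborhood $S'$ of $U\times\{0\}$. We may take $S'\cap\{\lambda=0\}=U$. Call the resulting family $C'$, and define $p'=(C'(\cdot,0),\lambda)$. This morphism is the identity on $\{\lambda=0\}$ and is \'etale along it. Shrinking $S'$ gives the required tooth.
\end{proof}

\section{A Runge theorem with poles}\label{sec:runge}

\subsection{Moving along a tooth}
Let $X$ be a connected Stein manifold, let $K\ne\emptyset$ be $\sigma$-convex for a section $\sigma$ of $L$, and let $Q\supset K$ be a connected $\cO(X)$-convex compact set. Let $\cA\subset\cO(K,U)$ consist of the uniform limits on $K$ of maps to $U$ which are meromorphic near $Q$ and holomorphic near $K$.

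Fix a tooth from Lemma \ref{lem:teeth} and a compact set $\Sigma'\subset U$. Choose $b=1$ on $S\cap p^{-1}(U\times\{0\})$, a closed subvariety of $\overline S$ disjoint from $\overline S\setminus S$. All other points of $\overline S$ over $U\times\{0\}$ lie outside $S$, so $\nu=1$ on this subvariety. For small $a_0,s_0>0$, it extends to a holomorphic section $\tau(y,a)$ of $p$ near $\Sigma'\times\{|a|\le a_0\}$, along which $\nu\ne0$ and $C_0\ne0$ for $|s|\le s_0$. The Taylor coefficients in $a$ of $b(\tau(y,a))$ are regular on $U$, because $p$ is \'etale.

\begin{lemma}\label{lem:move}
Let $f\in\cA$ map $K$ into the interior of $\Sigma'$. Let $\theta\not\equiv0$ be a holomorphic section of $L^{-1}$ such that the function $a=\sigma\theta$ satisfies $|a|<a_0$ on $K$. If $s\in\cO(K)$ and $0<|s|<s_0$ on $K$, then $C(\tau(f,a),s)\in\cA$.
\end{lemma}

\begin{proof}
By continuity we may assume that $f$ is meromorphic on a connected Stein neighborhood $\Omega$ of $Q$. Apply (F2) on $\Omega$ to the ideal of denominators of $f$. This gives a section $\delta$ of some $L^m$, without zeros on $K$, such that $\delta f$ is holomorphic. With $k$ as in Proposition \ref{prop:comb} and a small $\eta>0$, put
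\[
\beta=(f,a),\qquad\lambda=\eta(\theta^m\delta)^k.
\]
On a smaller connected neighborhood $\Omega'\Subset\Omega$ of $Q$, the function $\la\beta\ra|\theta^m\delta|$ is bounded. For small $\eta$ we therefore have $|\lambda|<\la\beta\ra^{-k}$ on $\Omega'\setminus\{\theta^m\delta=0\}$. The coefficients of $G_0(\beta,\lambda,\cdot)$ and $G_1(\beta,\lambda,\cdot)$ are bounded by a power of $|\theta^m\delta|^{-1}$, so they are meromorphic on $\Omega'$.

Near $K$ we have $\lambda=\eta a^l\kappa$, where $l=mk$ and $\kappa=(\delta/\sigma^m)^k$ has no zeros. Write $\tau=\tau(f,a)$ and
\[
b(\tau)=b_l(f,a)+a^lu_0,
\]
where $b_l$ is the Taylor polynomial of degree less than $l$ in $a$, and $u_0\in\cO(K)$. The function $u_1=\kappa\nu(\tau)^3/s$ has no zeros on $K$. By (F2) there is a meromorphic function $u$ on $X$, holomorphic near $K$, with $|u-u_0-\eta u_1|<\eta^2$ on $K$. Then $t=b_l(f,a)+a^lu$ is meromorphic on $\Omega$, and on $K$
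\[
t-b(\tau)=a^l(u-u_0)=O(\eta),\qquad\frac{\lambda\nu(\tau)^3}{t-b(\tau)}=\frac{\eta\kappa\nu(\tau)^3}{u-u_0}=s+O(\eta).
\]
The last quotient is holomorphic near $K$, also at the zeros of $a$. By Proposition \ref{prop:comb}(b), $G_0(\beta,\lambda,t)\not\equiv0$, and the meromorphic map $G(\beta,\lambda,t)$ on $\Omega'$ is holomorphic near $K$. It converges on $K$ to $C(\tau,s)$ as $\eta\to0$.
\end{proof}

\subsection{Homotopy invariance}
\begin{proposition}\label{prop:runge}
Let $X$ and $K$ be as above and let $Y$ be rationally connected. Suppose that $f\in\cO(K,Y)$ is homotopic on $K$ to a meromorphic map $F_0\colon X\merto Y$ which is holomorphic near $K$. Then, for every domain $\Omega$ with $K\subset\Omega\Subset X$, the map $f$ is a uniform limit on $K$ of meromorphic maps $\Omega\merto Y$ which are holomorphic near $K$.
\end{proposition}

\begin{proof}
Take $Q\supset\overline\Omega$ and lift $f$ and $F_0$ to an affine model $U$. By (F1), the lifts are joined by a homotopy of holomorphic maps near $K$. On $K$ its values lie in the intersection $\Sigma$ of $U$ with a closed ball. Since $F_0\in\cA$, it suffices to find $c'>0$ such that, if $f_1\in\cA$ and $f_1(K)\subset\Sigma$, then $\cA$ contains every $f_2\in\cO(K,U)$ within distance $c'$ of $f_1$ on $K$.

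Let $\Sigma'$ be a compact neighborhood of $\Sigma$. Choose finitely many teeth from Lemma \ref{lem:teeth} whose fields $\xi$ span $TU$ along $\Sigma$. Choose finitely many sections $\theta\not\equiv0$ of $L^{-1}$ without common zeros on $K$. Each pair gives a map
\[
m(x,y,s)=C\bigl(\tau(y,\sigma\theta(x)),s\bigr),\qquad m(x,y,0)=y.
\]
After multiplying the sections $\theta$ by a small constant, the vectors $\partial_sm(x,y,0)$ span $T_yU$ for all $(x,y)\in K\times\Sigma$. List each $m$ twice in succession, and compose these maps in the variable $y$, with independent parameters $s=(s_1,\dots,s_{2q})$. The composition has the form
\[
\Psi(x,y,s)=e\bigl(y,D(x,y)s+O(|s|^2)\bigr).
\]
Here $D$ is surjective and annihilates $s^*=(1,-1,\dots,1,-1)$. Let $R$ be a holomorphic right inverse of $D$ near the Stein compact set $K\times\Sigma$.

Fix a small $c>0$ and suppose that $f_2=e(f_1,w)$ with $|w|<c^2$. The equation $\Psi(x,f_1,cs^*+R\zeta)=f_2$ reads $\zeta+O((c+|\zeta|)^2)=w$. By contraction it has a solution $\zeta=O(c^2)$, holomorphic near $K$. All components of $cs^*+R\zeta$ have modulus between $c/2$ and $2c$. Applying Lemma \ref{lem:move} $2q$ times gives $f_2\in\cA$.
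\end{proof}

\subsection{Global approximation}
If $X$ has the homotopy type of a finite complex, then $\id_X$ is homotopic to a map with relatively compact image. Cutting off the homotopy gives, for any compact set $Q\subset X$, a continuous map
\begin{equation}\label{eq:compress}
\chi\colon X\to X,\qquad\chi(X)\Subset X,\qquad\chi=\id\text{ near }Q.
\end{equation}

\begin{proposition}\label{prop:global}
Let $X,K,Y,f$ be as in the main theorems. Suppose that there are a rationally connected variety $V$, a rational map $\psi\colon V\merto Y$ and a continuous map $h\colon X\to V$ such that $h(K)\subset\dom\psi$ and $\psi\circ h$ is homotopic to $f$ on $K$. Then \textup{(A)} holds.
\end{proposition}

\begin{proof}
By (F2) we may assume that $K$ is $\sigma$-convex. The complement of $\dom\psi$ has codimension at least two. By (F1), $h$ is homotopic to a holomorphic map $h_0\colon X\to V$, and near $K$ it is homotopic within $\dom\psi$ to some $h_1\in\cO(K,\dom\psi)$. Thus $h_0\simeq h_1$ and $\psi\circ h_1\simeq f$ on $K$.

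\emph{Step 1: reduction to finite homotopy type.} Lift $h_0$ to an affine model $U_V$ of $V$. Write the line bundle $L$ of $\sigma$ as the pullback of $\cO(1)$ under a holomorphic map $X\to J(\PP^k)$. Together with a proper embedding in $\C^m$, these maps embed $X$ as a closed submanifold of the affine manifold $X^\sharp=U_V\times J(\PP^k)\times\C^m$. Both $h_0$ and $L$ extend to $X^\sharp$. By Cartan's Theorem B, $\sigma$ extends as well, and $K$ remains $\sigma$-convex. The maps $f$ and $h_1$ extend near $K$ by a holomorphic retraction. Meromorphic maps on $X^\sharp$ which are holomorphic near $K$ restrict to $X$. So we may replace $X$ by $X^\sharp$.

\emph{Step 2.} Take $\chi$ as in \eqref{eq:compress} for the $\cO(X)$-convex hull $\widehat K$, and connected Stein domains with $\chi(X)\Subset\Omega\Subset\Omega_1\Subset X$. Proposition \ref{prop:runge} for $V$ gives a meromorphic map $H\colon\Omega_1\merto V$ close to $h_1$ on $K$. Then $\psi\circ H$ is holomorphic near $K$ and homotopic to $f$ on $K$. Proposition \ref{prop:runge} for $Y$, applied on $\Omega_1$, gives $F\colon\Omega\merto Y$ as close to $f$ on $K$ as we wish.

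By Lemma \ref{lem:factor}, $F=\psi'\circ h'$ near $\overline{\chi(X)}$, where $h'$ is a holomorphic map to a rationally connected variety $V'$ and $h'(K)\subset\dom\psi'$. The continuous map $h'\circ\chi\colon X\to V'$ is holomorphic near $\widehat K$. By (F1) we approximate it on $\widehat K$ by a holomorphic map $X\to V'$. Composing with $\psi'$ proves (A).
\end{proof}

\section{Removing blow-ups}

\subsection{Admissible modifications}
Let $T$ be a compact subset of a Euclidean space and let $T_0\subset T$ be closed. For continuous sections $x_1,\dots,x_c$ of complex line bundles $M_1,\dots,M_c$ on $T$, none of which has a zero on $T_0$, put
\[
T(x_1,\dots,x_c)=\bigl\{(z,\ell)\in\PP(M_1\oplus\dots\oplus M_c):(x_1(z),\dots,x_c(z))\in\ell\bigr\}.
\]
The projection to $T$ is a homeomorphism over $T_0$, so we regard $T_0$ as a subset.

\begin{definition}
A map $T(x_1,x_2)\to T$ is an \emph{elementary modification} of $(T,T_0)$. A continuous map of compact spaces $T'\to T$ which is a homeomorphism over $T_0$ is an \emph{admissible modification} if some finite tower of elementary modifications $T_r\to\dots\to T$ factors through it.
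\end{definition}

Elementary modifications can be pulled back. Hence admissible modifications are stable under composition and under products with a compact space. They also extend by the identity over a space attached along $T_0$, since each $x_i$ trivializes $M_i$ on $T_0$.

Let $Z$ be a closed submanifold of a smooth manifold $M$, with a complex structure on its normal bundle $N_Z$. A tubular neighborhood defines a blow-up $\Bl_ZM=(M\setminus Z)\cup\PP(N_Z)$. As a topological space over $M$ it does not depend on the tubular neighborhood. For complex submanifolds it is the usual blow-up.

\begin{lemma}\label{lem:admissible}
\begin{enumerate}[(a)]
\item $T(x_1,\dots,x_c)\to T$ is admissible.
\item If $T\subset M$ and $Z\cap T_0=\emptyset$, then $\Bl_ZM\to M$ is admissible over $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The cases $c\le2$ are clear. On $T_1=T(x_1,x_2)$, the pair $(x_1,x_2)$ is a section $x'$ of the tautological line subbundle of $M_1\oplus M_2$. The space $T_1(x',x_3,\dots,x_c)$ maps to $T(x_1,\dots,x_c)$, so induction on $c$ applies.

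(b) We use induction on $\dim Z$. Write $N_Z=M_1|_Z\oplus\dots\oplus M_k|_Z\oplus R$, where the $M_i$ are line bundles on $M$ which are trivial on $T_0$. We use a second induction on the rank of $R$.

If $R=0$, the tubular coordinates are sections $x_i$ of $M_i$ near $Z$. Extend them to $T$ without zeros on $T_0$. Any new common zeros stay away from $Z$, so $T(x_1,\dots,x_k)$ maps to $\Bl_ZM$, and (a) applies.

If $R\ne0$, let $Z_1\subset Z$ be the zero set of a transverse section $s$ of $R$. Near $Z_1$, identify $M$ with the total space of $(R\oplus N_Z)|_{Z_1}$, so that $Z$ is the first summand and $s$ is the tautological section. The blow-up $\widetilde M=\Bl_{Z_1}M$ is admissible, because $\dim Z_1<\dim Z$. Let $\cO(E)$ be the line bundle of its exceptional divisor, with canonical section $s_E$. The strict transform $\widetilde Z$ has normal bundle $N_Z\otimes\cO(-E)$, and $s/s_E$ is a section of $R\otimes\cO(-E)$ without zeros on $\widetilde Z$. This splits off one more line bundle, and $\cO(E)$ is trivial on $T_0$. By the second induction, $\Bl_{\widetilde Z}\widetilde M\to\widetilde M$ is admissible. Finally, $\Bl_{\widetilde Z}\widetilde M$ maps to $\Bl_ZM$, since a line in $N_Z\otimes\cO(-E)$ determines a line in $N_Z$.
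\end{proof}

\subsection{Virtual extensions}
From now on $T$ is connected and $T_0\ne\emptyset$.

\begin{definition}
A continuous map $g_0\colon T_0\to Y$ \emph{extends virtually} to $T$ if, for every $\epsilon>0$, there are a rationally connected variety $V$, a rational map $\psi\colon V\merto Y$ and a continuous map $h\colon T\to V$ such that $h(T_0)\subset\dom\psi$ and $\psi\circ h$ is within $\epsilon$ of $g_0$ on $T_0$.
\end{definition}

\begin{proposition}\label{prop:descent}
Let $T'\to T$ be an admissible modification of $(T,T_0)$, and let $g$ be a continuous map from $T'$ to a rationally connected variety $Y$. Then $g|_{T_0}$ extends virtually to $T$.
\end{proposition}

\begin{proof}
We may assume that $T'$ is a tower of elementary modifications. All its stages are connected. We descend one stage at a time, each time taking the previous $V$ as the new target. This is possible because an approximation of $h|_{T_0}$ still takes values in $\dom\psi$. So let $T'=T(x_1,x_2)$, and lift $g$ to an affine model $U$.

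\emph{Step 1: normalization.} Let $T\subset\R^m$. We may assume that $M_1,M_2$ are holomorphic line bundles on a connected Stein neighborhood $\Omega$ of $T$ in $\C^m$. Give $\Lambda=M_1\otimes M_2^{-1}$ a Hermitian norm, and write $P=\PP(M_1\oplus M_2)=\Lambda\cup\{\infty\}$, with fiber coordinate $t$. Then $T'$ is the union of the graph of $t(z)=x_1(z)/x_2(z)$ and the fibers over $Z=\{x_1=x_2=0\}$. Extend $g$ to a bounded continuous map on a neighborhood $\mathcal N$ of $T'$ in $P|_T$.

Choose a compact neighborhood $D\subset T\setminus T_0$ of $\{x_1=0\}$ such that $\mathcal N$ contains the zero section over $D$. After rescaling the norm, $\mathcal N$ contains $\{z\in D,\ |t|\le1\}$, and all points of $T'$ with $|t|\le2$ lie over the interior of $D$. Near $Z$, the set $\mathcal N$ contains whole fibers. Compose $g$ with a fiber-preserving self-map of $P|_T$, supported over a small neighborhood of $Z$, which collapses $\{|t|\ge1\}$ to $\infty$ near $Z$. We obtain a compact neighborhood $T^0\subset D$ of $Z$ with
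\begin{equation}\label{eq:const}
g(z,t)=g(z,\infty)\qquad(z\in T^0,\ |t|\ge1).
\end{equation}
By (F3), replace $x_1,x_2$ by nearby holomorphic sections on $\Omega$. The new $T'$ still lies in $\mathcal N$, the new $Z$ lies in the interior of $T^0$, and $g|_{T_0}$ changes arbitrarily little. Let $T^1$ and $T^2$ be the subsets of $T\setminus\operatorname{int}T^0$ on which $|t(z)|\le1$ and $|t(z)|\ge1$, respectively. Then $T^1\subset D$ and $T_0\subset T^2$.

Fix $R>0$ such that $e(y,\cdot)$ is a chart on the ball $\BB_{6R}\subset\C^n$ for all $y$ near the closure of $g(\mathcal N)$. Below, \emph{close} refers to a tolerance which is small compared with $R$ and with the given $\epsilon$.

\emph{Step 2: meromorphic discs.} On the circle bundle $\{z\in D,\ |t|=1\}$, approximate $g$ by a Fej\'er mean $\sum_{|j|\le j_0}a_j(z)t^j$, and compose with a holomorphic retraction from a neighborhood of $U$ in $\C^N$ onto $U$. The resulting map $g^\flat$ is close to $g$ on the circle bundle. It is defined for $1/\varrho\le|t|\le\varrho$, with some fixed $\varrho>1$. By \eqref{eq:const} it equals $g(z,\infty)$ for $z\in T^0$. Applying (F3) to the coefficients $a_j$, we see that $e(g^\flat(z,t),w)$ is a uniform limit of holomorphic maps on
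\[
K_1=\{(z,t,w):z\in D,\ 1/\varrho\le|t|\le\varrho,\ |w|\le5R\}.
\]
Since $g$ is defined on the disc bundle, these maps are homotopic on $K_1$ to $g_1(z)$, where $g_1$ is a holomorphic approximation of $g(\cdot,0)$ on a Stein neighborhood $\Omega_D$ of $D$.

The set $K_1$ is $t$-convex in the Stein manifold $\Lambda|_{\Omega_D}\times\C^n$. Indeed, $D$ is polynomially convex, and by (F3) points over $D$ with $|t|>\varrho$ or $0<|t|<1/\varrho$ are separated from $K_1$ by functions $a(z)t^{\pm1}$. Apply Proposition \ref{prop:runge} to $\overline U$ on each component. We obtain a meromorphic map $F$ to $\overline U$, defined near $\{z\in D,\ |t|\le\varrho,\ |w|\le5R\}$, which is holomorphic near $K_1$ and approximates $e(g^\flat,w)$ on $K_1$ as well as we wish.

\emph{Step 3: closing the discs to spheres.} Let $g_\infty$ be a holomorphic approximation of $g(\cdot,\infty)$ near $T^0$. For $z$ near $T^0$, $1/\varrho<|t|<\varrho$ and $|w|\le4R$, write
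\[
F(z,t,w)=e\bigl(g_\infty(z),w+c(z,t,w)\bigr).
\]
With $\varrho$ fixed, we can make $c$ and $\partial_wc$ arbitrarily small. Let $[\,\cdot\,]_+$ and $[\,\cdot\,]_-$ denote the parts of a Laurent series in $t$ with nonnegative and negative exponents. For $|w|<3R$, the contraction principle in bounded holomorphic functions of $(z,t,w)$ solves
\[
w_+=w-[c(z,t,w_+)]_+,\qquad w_-=w+[c(z,t,w_+)]_-.
\]
Both solutions are close to $w$. They are holomorphic for $|t|<\varrho$ and for $1/\varrho<|t|\le\infty$, respectively, and $w_++c(z,t,w_+)=w_-$. Thus $F(z,t,w_+)$ and $e(g_\infty(z),w_-)$ glue to a meromorphic map $G(z,t,w)$, defined for $z$ near $T^0$ and \emph{all} $t\in P_z$.

\emph{Step 4: patching.} Let $g_2$ be a holomorphic approximation of $g(z,t(z))$ near $T^2$. Let $\Omega_i\subset\C^m$ be a small neighborhood of $T^i$. On $\Omega_i\times\BB_{3R}$ define
\[
\varphi_0=G(z,t(z),w),\qquad\varphi_1=F(z,t(z),w),\qquad\varphi_2=e(g_2(z),w).
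\]
These are meromorphic maps, because the graph of $t(z)$ is a hypersurface, whereas indeterminacy sets have codimension at least two.

Over $\Omega_0\cap\Omega_1$ we have $\varphi_0(z,w)=\varphi_1(z,w_+(z,t(z),w))$. Over $\Omega_0\cap\Omega_2$ and $\Omega_1\cap\Omega_2$, the maps $\varphi_0$ and $\varphi_1$, respectively, are holomorphic and close to the chart $\varphi_2$. We therefore have holomorphic transition maps $\gamma_{ij}$ on $(\Omega_i\cap\Omega_j)\times\BB_{2R}$, close to $w$, with
\[
\varphi_j(z,w)=\varphi_i(z,\gamma_{ij}(z,w)).
\]
They satisfy the cocycle condition because $\varphi_2$ is injective in $w$. Glue the sets $\Omega_i\times\BB_R$ by these maps. The graphs of the identifications are closed, so the result is a Hausdorff complex manifold $W$. The $\varphi_i$ define a meromorphic map $\varphi\colon W\merto\overline U$.

Take $w=0$ over $T^0$, and extend by Tietze's theorem first over $T^1$ and then over $T^2$, preserving the small bounds. This gives a continuous map $T\to W$. It sends $T_0$ into $\Omega_2\times\BB_R$, where $\varphi$ is holomorphic, and its composition with $\varphi$ is close to $g$ on $T_0$. By (F3), approximate it by a holomorphic map from a connected Stein neighborhood of $T$ to $W$. Composing with $\varphi$ gives a meromorphic map which is holomorphic near $T_0$ and close to $g$ on $T_0$. Lemma \ref{lem:factor} for $\overline U$, followed by the projection $U\to Y$, gives $V$, $\psi$ and $h$.
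\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:main1}}
Assume (A), and choose $F=[\widetilde F]$ so close to $f$ that the two maps are homotopic near $K$. The components of $\widetilde F$ generate an ideal sheaf $\cI$ without zeros on $K$, and $F$ is holomorphic on $\Bl_\cI X$. Cutting off the homotopy near $K$ gives (T).

Assume (T), and let $X$ have finite homotopy type. Take $\chi$ as in \eqref{eq:compress} with $Q=K$, and a connected compact set $T\supset\chi(X)$. By (F4) and Lemma \ref{lem:admissible}, $X''\to X$ restricts to an admissible modification of $(T,K)$, and $f|_K$ extends continuously to it. By Proposition \ref{prop:descent}, $f|_K$ extends virtually to $T$. If $(V,\psi,h)$ corresponds to a small $\epsilon$, then $\psi\circ h\simeq f$ on $K$. Proposition \ref{prop:global}, applied to $h\circ\chi$, proves (1).

Every relatively compact domain lies in a component of a regular sublevel set of a strictly plurisubharmonic exhaustion function. This component is Stein and has finite homotopy type, so (1) gives the first assertion of (2). The second is Proposition \ref{prop:global} with $V=Y$. \qed

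\subsection{Attaching cells}
Condition (T) implies the cohomological conditions in Theorems \ref{thm:main2} and \ref{thm:main3}. To see this, let $\pi\colon X''\to X$ be as in (F4), and let $g\colon X''\to Y$ be the continuous extension. The proper holomorphic map $\pi$ has Gysin maps $\pi_*$ in complex cobordism \cite{Qu71} and in ordinary cohomology. They commute with restriction to open sets, and $\pi$ is biholomorphic over a neighborhood of $K$. Hence $\pi_*g^*u$ restricts to $f^*u$, for every class $u$ on $Y$.

It remains to deduce (A) from these conditions. Call a connected finite cell complex $A\supset Y$ \emph{good} if $\id_Y$ extends virtually to $A$. Thus $Y$ itself is good.

\begin{lemma}\label{lem:cells}
Let $A$ be good.
\begin{enumerate}[(a)]
\item If $\alpha\colon S^{k-1}\to A$ extends continuously to an admissible modification $T'$ of $(D^k,S^{k-1})$, then $A\cup_\alpha D^k$ is good.
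\item If $f|_K$ is homotopic in $A$ to the restriction of a continuous map $X\to A$, then \textup{(A)} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(V,\psi,h)$ correspond to $A$ and a small $\epsilon$. In (a), $A\cup_\alpha T'$ is an admissible modification of $(A\cup_\alpha D^k,A)$ which retracts onto $A$. So $h$ extends to it, and Proposition \ref{prop:descent} for the target $V$ shows that $h$ extends virtually to $A\cup_\alpha D^k$. Composing with $\psi$ proves (a). In (b), the homotopy extension theorem gives a map $X\to A$ equal to $f$ on $K$. Compose it with $h$ and apply Proposition \ref{prop:global}.
\end{proof}

We shall also use the fact that rationally connected varieties are simply connected \cite[Corollary 4.18]{De01}.

\subsection{Proof of Theorem \ref{thm:main2}}
Let $\underline{MU}_q$ be the space representing $MU^q$. We need the description of its homology by Wilson \cite{Wi73} and Ravenel and Wilson \cite{RW77}; see also \cite[\S17]{BJW95}. For $q\ge2$, the space $\underline{MU}_q$ is simply connected, and its integral homology is free of finite type. As a Pontryagin ring, this homology is generated by the images of the fundamental classes under the maps
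\begin{equation}\label{eq:RW}
(S^1)^\varepsilon\times\PP^{i_1}\times\dots\times\PP^{i_r}\to\underline{MU}_q\qquad(\varepsilon\in\{0,1\},\ r\ge1,\ i_1,\dots,i_r\ge1)
\end{equation}
which represent the classes $a\,\iota^\varepsilon x_1\cdots x_r$. Here $a\in MU^*(\mathrm{pt})$, $\iota$ is the generator of $\widetilde{MU}{}^1(S^1)$, and $x_j$ is the first Chern class of $\cO(1)$ on the $j$-th projective space. In Hopf ring notation, these generators are $[a]\circ e^{\varepsilon}\circ b_{i_1}\circ\dots\circ b_{i_r}$.

The differentials in the Atiyah--Hirzebruch spectral sequence for $MU^*(Y)$ are torsion, so they vanish. Choose classes $u_j\in\widetilde{MU}{}^{q_j}(Y)$, with $q_j\ge2$, which map to a basis of $\widetilde H^*(Y;\Z)$. They define a map
\[
u\colon Y\to\bW=\prod_j\underline{MU}_{q_j}
\]
which is surjective on cohomology. We treat maps to $\bW$ as inclusions, by mapping cylinders. Then $H_*(\bW,Y)$ is free of finite type, and $H_*(\bW)$ maps onto it.

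\emph{Step 1: representing homology classes.} Let $k\ge2$. We claim that every $z\in H_k(\bW)$ is the image of the fundamental class under a map $\varphi\colon(T',\partial T')\to(\bW,\mathrm{pt})$. Here $T'$ is a compact connected oriented $k$-manifold which is an admissible modification of $(D^k,S^{k-1})$.

By \eqref{eq:RW} and the K\"unneth formula, $z$ is a sum, with signs, of images of fundamental classes under maps $(S^1)^j\times P\to\bW$. In each of them $P$ is a product of projective spaces, of total dimension $m\ge1$, and $j+2m=k$. We may take the map to be constant on $(S^1)^j\times\{\mathrm{pt}\}$, since the classes $x_1,\dots,x_r$ vanish there.

The blow-up of $D^{2m}$ at its center is diffeomorphic to $\PP^m$ minus an open ball. Resolve a birational map $\PP^m\merto P$ by blow-ups with smooth centers, and choose the ball small and away from their images. By Lemma \ref{lem:admissible}, this gives an admissible modification $T_P$ of $(D^{2m},S^{2m-1})$, with a map $(T_P,\partial T_P)\to(P,\mathrm{pt})$ of degree $\pm1$. Embed the manifolds $(S^1)^j\times D^{2m}$ disjointly in the interior of $D^k$, one for each summand and with the appropriate orientation. Replace each of them by $(S^1)^j\times T_P$, and send the rest of $D^k$ to the base point. This proves the claim.

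\emph{Step 2: good approximations to $\bW$.} We construct simply connected good complexes $Y=A_1\subset A_2\subset\cdots$, and extensions of $u$ to them, such that
\[
H_i(\bW,A_k)=0\quad(i\le k),\qquad H_i(\bW,Y)\xrightarrow{\ \cong\ }H_i(\bW,A_k)\quad(i>k).
\]
By Whitehead's theorem, $(\bW,A_k)$ is then $k$-connected.

Given $A_{k-1}$, lift a basis of $H_k(\bW,A_{k-1})$ to $H_k(\bW)$, and represent each lift $z$ by a map $\varphi$ as in Step 1. The manifold $T'$ has nonempty boundary, so it has the homotopy type of a complex of dimension less than $k$. Hence $\varphi$ is homotopic to a map $\varphi'\colon T'\to A_{k-1}$. Attach a $k$-cell along $\varphi'|_{S^{k-1}}$. The homotopy, restricted to $S^{k-1}$, maps this cell to $\bW$, where it represents $\pm z$ in $H_k(\bW,A_{k-1})$. Let $A_k$ be the result of attaching all these cells. It is good by Lemma \ref{lem:cells}(a). The map $H_k(A_k,A_{k-1})\to H_k(\bW,A_{k-1})$ is an isomorphism, so the exact sequence of the triple gives the two conditions.

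\emph{Step 3.} Suppose that the classes $f^*u_j$ extend to $X$. The extensions define a map $X\to\bW$ which is homotopic to $u\circ f$ near $K$. For $k>2\dim X$, the map $A_k\to\bW$ induces a bijection on homotopy classes of maps from $X$ and from its open subsets. So we obtain a map $X\to A_k$ which is homotopic to $f$ near $K$, and Lemma \ref{lem:cells}(b) gives (A). \qed

\begin{proof}[Proof of Corollary \ref{cor:torus}]
The torus $K$ is $\sigma$-convex for $\sigma=z_1\cdots z_n$. Every continuous map $K\to Y$ is a limit of holomorphic ones, by Laurent approximation and retraction in an affine model. The condition of Theorem \ref{thm:main2} says that $f^*$ vanishes on reduced complex cobordism. If it holds, then $f^*$ vanishes on reduced cohomology, since $MU^*(Y)\to H^*(Y;\Z)$ is onto. The converse holds because the natural map $MU^*(K)\to H^*(K;MU^*(\mathrm{pt})\otimes\mathbb Q)$ is injective for a torus.
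\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}
Write $H_i=H_i(Y;\Z)$. By Whitehead's exact sequence \cite{Wh50}, the Hurewicz map $\pi_3(Y)\to H_3$ is onto, and its kernel is generated by finitely many classes $\beta\circ\eta$, where $\beta\in\pi_2(Y)$ and $\eta$ is the Hopf map. Each such class extends over the blow-up of $D^4$ at its center. Attaching $4$-cells along these classes gives a good complex $A$, by Lemma \ref{lem:cells}(a).

We have $\pi_i(A)=H_i(A;\Z)=H_i$ for $i=2,3$. Choose classes in $H^i(A;H_i)$ which induce the identity on $H_i$. They define a $4$-connected map $A\to K(H_2,2)\times K(H_3,3)$. The manifold $X$ and the Stein neighborhoods of $K$ have the homotopy type of complexes of dimension at most $3$. So homotopy classes of maps from them to $A$ are classified by the pullbacks of these two classes. If the pullbacks under $f$ extend to $X$, then $f$ is homotopic in $A$, near $K$, to the restriction of a map $X\to A$. Lemma \ref{lem:cells}(b) gives (A). \qed

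\end{document}
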